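\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ovt}{\mathbin{\bar\otimes}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\mass}{\mathfrak m}
\newcommand{\td}{\tilde\delta}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Closable derivations and Cartan subalgebras]{Closable derivations, split bimodules and Cartan subalgebras of II$_1$ factors}
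\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a non-amenable II$_1$ factor with a real closable derivation into a multiple of the coarse bimodule which is not approximately inner. We prove that $M$ is not $L^2$-rigid and has no Cartan subalgebra. This weakens the hypothesis and strengthens the conclusion of a theorem of Dabrowski and Ioana, and proves their conjecture on Cartan subalgebras. In particular, any $n\geqslant2$ variables with finite free Fisher information generate a prime factor without Cartan subalgebras. We also prove that if $\Gamma$ is any countable group with positive first $\ell^2$-Betti number, then $L(\Gamma)$ has no Cartan subalgebra and $L^\infty(X)\rtimes\Gamma$ has a unique one, up to unitary conjugacy, for every free ergodic probability measure preserving (pmp) action. Neither weak amenability nor Connes embeddability is assumed.
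\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Background}
A von Neumann subalgebra $A\subset M$ is \emph{regular} if its normalizer $\mathcal N_M(A)$ generates $M$, and is a \emph{Cartan subalgebra} if it is also maximal abelian. There are two main methods for excluding Cartan subalgebras or proving their uniqueness. Voiculescu's free entropy method \cite{Vo95} needs matrix approximations. The method of Ozawa and Popa \cite{OP07,OP08}, which belongs to Popa's deformation/rigidity theory, needs weak amenability. Popa and Vaes extended the second method to crossed products. They showed that every weakly amenable group $\Gamma$ with $\beta_1^{(2)}(\Gamma)>0$ is \emph{$\mathcal C$-rigid}: each of its free ergodic pmp actions produces a factor with a unique Cartan subalgebra \cite{PV11}. Ioana used their work to treat amalgamated free products \cite{Io12}.

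Primeness can be proved with no approximation hypothesis. Peterson did so for the factors of groups with $\beta_1^{(2)}(\Gamma)>0$, by means of closable derivations into
$$\cH=(L^2(M)\ovt L^2(M))^{\oplus\infty}.$$
He calls $M$ \emph{$L^2$-rigid} if, for every densely defined real closable derivation $\delta$ into $\cH$, the semigroup $\exp(-t\delta^*\bar\delta)$ tends to the identity uniformly in $\|\cdot\|_2$ on the unit ball. A non-amenable II$_1$ factor which is not $L^2$-rigid is prime and does not have property Gamma \cite[Corollary 4.6]{Pe06}. See \cite{KW26} for a recent non-tracial version of this theory.

Dabrowski and Ioana \cite[Theorem 1.1]{DI12} proved that $M$ is not $L^2$-rigid as soon as some such $\delta$ is unbounded and has a \emph{non-amenability set} in its domain. This is a finite set $S$ for which an inequality $\|\xi\|\leqslant K\sum_{x\in S}\|x\xi-\xi x\|$ holds on $L^2(M)\ovt L^2(M)$. They conjectured that such a derivation also rules out Cartan subalgebras \cite[Section 1.2]{DI12}. They confirmed this for algebraic derivations, and for free difference quotients with Lipschitz conjugate variables. Their conjecture contains the well-known problem of whether a group factor $L(\Gamma)$ with $\beta_1^{(2)}(\Gamma)>0$ can have a Cartan subalgebra. The companion problem asks whether all such groups are $\mathcal C$-rigid; see \cite{PV11,Io18}.

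\subsection{Statement of main results}
We prove the conjecture and solve both problems. A derivation $\delta:M_0\to\cH$ is \emph{approximately inner} if there is a net $v_i\in\cH$ with $\|xv_i-v_ix-\delta(x)\|\to0$ for all $x\in M_0$.

\begin{theorem}\label{main}
Let $M$ be a non-amenable II$_1$ factor, $M_0\subset M$ a weakly dense unital $*$-subalgebra, and $\delta:M_0\to(L^2(M)\ovt L^2(M))^{\oplus\infty}$ a real closable derivation. Assume that $\delta$ is not approximately inner. This holds, in particular, if $\delta$ is unbounded and $M_0$ contains a non-amenability set. Then:
\begin{enumerate}
\item $M$ is not $L^2$-rigid, so it is prime and does not have property Gamma.
\item $M$ has no diffuse amenable regular von Neumann subalgebra. In particular, it has no Cartan subalgebra.
\item $B\ovt M$ has no Cartan subalgebra, for any tracial von Neumann algebra $B$.
\end{enumerate}
\end{theorem}

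Part (2) follows from part (1) and the next result.

\begin{theorem}\label{rigid}
A non-amenable II$_1$ factor with a diffuse amenable regular von Neumann subalgebra is $L^2$-rigid.
\end{theorem}

Our first application concerns the free Fisher information $\Phi^*$ of \cite{Vo98}.

\begin{corollary}\label{fisher}
Let $(M,\tau)$ be generated by $n\geqslant2$ algebraically free self-adjoint elements with $\Phi^*(X_1,\dots,X_n)<\infty$. Then $M$ is a II$_1$ factor satisfying (1)--(3) of Theorem \ref{main}.
\end{corollary}

Factoriality and the failure of property Gamma are due to Dabrowski \cite{Da08}. In \cite{DI12}, primeness required $n\geqslant3$ or bounded first and second order conjugate variables, and the absence of Cartan subalgebras required Lipschitz conjugate variables. For recent structural results under further hypotheses, see \cite{Di26a,Di26b}. We do not treat the weaker assumption $\chi^*(X_1,\dots,X_n)>-\infty$.

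For groups we obtain the following.

\begin{theorem}\label{groups}
Let $\Gamma$ be a countable group with $\beta_1^{(2)}(\Gamma)>0$, let $\Gamma\curvearrowright(Q,\tau)$ be a trace preserving action, and put $N=Q\rtimes\Gamma$. Then every amenable regular von Neumann subalgebra $A\subset N$ satisfies $A\prec_NQ$.

Consequently, $L(\Gamma)$ has no Cartan subalgebra, and for every free ergodic pmp action $\Gamma\curvearrowright X$, every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.
\end{theorem}

Uniqueness was known for weakly amenable $\Gamma$ \cite{PV11}, and for classes of groups with a splitting or an algebraic cocycle \cite{Io12,DI12}. Uniqueness among group measure space Cartan subalgebras was known under additional rigidity assumptions \cite{CP10,Va10}.

\begin{corollary}\label{betti}
Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be free ergodic pmp actions of arbitrary countable groups. If $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$, then $\beta_1^{(2)}(\Gamma)=\beta_1^{(2)}(\Lambda)$.
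\end{corollary}

\subsection{Comments on the proofs}
Let $A\subset M$ be amenable and $\phi_t=\exp(-t\delta^*\bar\delta)$. As $t\to0$, the states
$$\omega_t(x\otimes a^{\op})=\tau(x\phi_t(a))$$
on $M\otimes_{\min}A^{\op}$ become almost invariant under the normalizer of $A$. Hence so do their normal parts with respect to $M\ovt A^{\op}$. If the mass $m(t)$ of the normal part stays away from zero, we obtain a local form of the weak compactness of Ozawa and Popa \cite{OP07}. Popa's spectral gap argument \cite{Po06}, as adapted to derivations in \cite{Pe06,OP08}, then gives uniform convergence of $\phi_t$ on a corner of $A$.

The new point is that the opposite case gives uniform convergence too. We prove that
\begin{equation}\label{intro}
\|a\|_2^2-\|\phi_t(a)\|_2^2\leqslant10\sqrt{m(t)},\qquad a\in(A)_1.
\end{equation}
This inequality replaces weak amenability. To prove it, we lift $\phi_t$ to a completely positive map into $M*L(\mathbb F_\infty)$ whose first order term is $\delta$. The lift is inspired by the free dilations of Shlyakhtenko and Dabrowski \cite{Sh07,Da10a,Da10b}. It is not multiplicative, but it requires no regularity of $\delta$. Next, a reduced word of the free product has small norm after compression by an element of $M$ of small trace. So the singular part of a state does not see the first order term. This bounds the energy of the singular part by the rate at which it loses mass, and integration gives \eqref{intro}.

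Throughout we carry a coefficient algebra $B$. The relative form of weak compactness that results is modeled on \cite{PV11}, and the passage to crossed products uses the comultiplication of \cite{PV09,PV11}.

\subsection{Organization of the paper}
Section 2 collects known facts. Section 3 constructs the lift, and Section 4 proves \eqref{intro}. Section 5 contains a general theorem on normalizers, from which the results above are deduced in Section 6.

\section{Preliminaries}

\subsection{Terminology}
A tracial von Neumann algebra carries a faithful normal tracial state $\tau$. Subalgebras are unital. The algebras in the main results have separable predual, while auxiliary algebras need not. We write $(M)_1$ for the unit ball, $\cU(M)$ for the unitary group, and $\odot$ for the algebraic tensor product. Inner products are linear in the first variable.

A normal completely positive (c.p.) map $\Psi:A\to N$ between tracial von Neumann algebras determines an $N$-$A$ bimodule with a cyclic vector $\Omega$ such that
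$$\langle x\Omega a,\Omega\rangle=\tau(x\Psi(a)).$$
We call it the \emph{bimodule of $\Psi$}. If $A$ is amenable, then for every $N$-$A$ bimodule the representation of $N\odot A^{\op}$ extends to $N\otimes_{\min}A^{\op}$ \cite{Co76,EL77}.

\subsection{Intertwining and relative amenability}
Let $A,B,P\subset N$ be von Neumann subalgebras. By Popa's criterion \cite{Po03}, $A\nprec_NB$ if and only if there is a net $a_i\in\cU(A)$ with $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in N$. Two Cartan subalgebras $A,B$ of a II$_1$ factor $N$ with $A\prec_NB$ are unitarily conjugate \cite[Theorem A.1]{Po01}.

Let $p\in P'\cap N$ be a non-zero projection. Then $Pp$ is \emph{amenable relative to $B$} if $p\langle N,e_B\rangle p$ has a $Pp$-central positive functional which equals $\tau$ on $pNp$ \cite{OP07}. If $N=B\ovt M$, then $\langle N,e_B\rangle=B\ovt\mathbb B(L^2(M))$.

\subsection{Closable derivations}
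Give $\cH=(L^2(M)\ovt L^2(M))^{\oplus\infty}$ the actions $x(a\otimes b)y=xa\otimes by$ and the involution $J(a\otimes b)=b^*\otimes a^*$. Let $\delta:M_0\to\cH$ be a closable derivation on a weakly dense $*$-subalgebra. It is \emph{real} if some conjugate-linear isometric involution sends $x\delta(y)z$ to $z^*\delta(y^*)x^*$ for all $x,y,z\in M_0$.

We may always assume that $J\delta(x)=\delta(x^*)$. Indeed, put $\delta^\dagger(x)=J\delta(x^*)$ and
$$\delta'=\tfrac12(\delta+\delta^\dagger)\oplus\tfrac1{2i}(\delta-\delta^\dagger).$$
Then $\delta'$ has this property and $\|\delta'(x)\|=\|\delta(x)\|$, so it defines the same semigroup. If $\delta'$ is approximately inner, then so is $\delta$.

For $t\geqslant0$ and $h>0$, put
$$\Delta=\delta^*\bar\delta,\qquad\phi_t=e^{-t\Delta},\qquad\zeta_h=(1+h\Delta)^{-1/2},\qquad\td_h=\sqrt h\,\bar\delta\zeta_h.$$
The maps $\phi_t,\zeta_h$ are unital, trace preserving and c.p.\ on $M$ \cite{Sa90,DL92,Pe06}. The $\td_h$ are contractions which tend to $0$ strongly as $h\to0$, and $\td_h^*\td_h=1-\zeta_h^2$. We keep the same symbols for the amplifications of these operators to $\cK\otimes L^2(M)$, for any Hilbert space $\cK$.

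Let $B$ be tracial and $\cM=B\ovt M$. For $\cK=L^2(B)$, the amplified operators are those attached to the real closable derivation $\id\otimes\delta:B\odot M_0\to L^2(B)\otimes\cH$. Thus Peterson's estimate, in the form of \cite[Lemma 4.1]{OP08}, applies to them.

\begin{lemma}[\cite{Pe06,OP08}]\label{peterson}
For $a,x\in\cM$, both $\|\zeta_h(a)\td_h(x)-\td_h(ax)\|$ and $\|\td_h(x)\zeta_h(a)-\td_h(xa)\|$ are at most $10\|x\|\|a\|^{1/2}\|\td_h(a)\|^{1/2}$.
\end{lemma}

Call a bounded set $\Sigma\subset\cM$ \emph{rigid} if $\sup_{x\in\Sigma}\|\phi_t(x)-x\|_2\to0$ as $t\to0$. By the spectral theorem, this is equivalent to $\sup_{x\in\Sigma}\|\td_h(x)\|\to0$ as $h\to0$. The next lemma is standard.

\begin{lemma}\label{leibniz}
\begin{enumerate}
\item $\|\td_h(xy)\|\leqslant\|x\|\|\td_h(y)\|+\|\td_h(x)\|\|y\|$ for $x,y\in\cM$.
\item Let $G<\cU(\cM)$ be a subgroup and $e\in G'\cap\cM$ a projection. If $Ge$ is rigid, then so is $(G'')_1e$.
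\end{enumerate}
\end{lemma}

\begin{proof}
In the bimodule of $\zeta_h^2$ we have $\|[x,\Omega]\|=\sqrt2\|\td_h(x)\|$, which gives (1). For (2), let $\eps=\sup_{u\in G}\|[ue,\Omega]\|$. Then $\|[u,e\Omega e]\|\leqslant\eps$ for $u\in G$. The vector of least norm in the closed convex hull of $\{ue\Omega eu^*\}_{u\in G}$ is $G''$-central and lies within $\eps$ of $e\Omega e$. The vectors $e\Omega$ and $\Omega e$ also lie within $\eps$ of $e\Omega e$. Hence $\|[xe,\Omega]\|\leqslant4\eps$ for $x\in(G'')_1$.
\end{proof}

\subsection{Operator-valued semicircular systems}\label{semicircular}
Let $\cK$ be a $B$-$B$ bimodule with an anti-unitary involution $J$ such that $J(a\xi b)=b^*(J\xi)a^*$. Shlyakhtenko's construction \cite{Sh99} (see also \cite[Section 3]{KV16}) gives a tracial von Neumann algebra $\hat B\supset B$ with
$$L^2(\hat B)=L^2(B)\oplus\cK\oplus(\cK\otimes_B\cK)\oplus\cdots.$$
It is generated by $B$ and the operators $\ell(\xi)+\ell(\xi)^*$, where $\xi=J\xi$ is a bounded vector and $\ell(\xi)$ is the creation operator.

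Apply the same construction to the $\cM$-$\cM$ bimodule $\cK\otimes L^2(M)$. The resulting algebra acts standardly on $L^2(\hat B)\otimes L^2(M)$ and contains $\hat B\ovt M$, with the same trace vector. So it equals $\hat B\ovt M$. We will use the following consequence.

\begin{lemma}\label{bounded}
Let $\xi\in\cK\otimes L^2(M)$ be fixed by the involution and satisfy $\|x\xi\|\leqslant\|x\|_2$ for all $x\in\cM$. Then $\xi$, viewed in $L^2(\hat B\ovt M)$, is a self-adjoint element of $\hat B\ovt M$ of operator norm at most $2$.
\end{lemma}

\section{Derivations and completely positive lifts}

In Sections 3--5 we fix a tracial von Neumann algebra $M$ and a closable derivation $\delta:M_0\to\cH$ with $J\delta(x)=\delta(x^*)$.

Let $F\cong L(\mathbb F_\infty)$ be generated by free standard semicircular elements $s_1,s_2,\dots$, and put $\tilde M=M*F$. Let $e_j\in\cH$ be the vector $1\otimes1$ in the $j$-th summand, and $\cH_0=\operatorname{span}\{ae_jb\mid a,b\in M_0,\ j\geqslant1\}$. The rule $(ae_jb)\#s=as_jb$ defines an $M$-bimodular isometry $\xi\mapsto\xi\#s$ from $\cH$ into $L^2(\tilde M)\ominus L^2(M)$. Put $\kappa=1-\exp(-1)>1/2$.

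\begin{theorem}\label{lift}
There are unital trace preserving c.p.\ maps $\beta_t:M\to\tilde M$, $t>0$, such that $E_M\circ\beta_t=\phi_t$ and
\begin{equation}\label{firstorder}
\lim_{t\to0}\frac1{\sqrt t}\langle\beta_t(x),\xi\#s\rangle=\kappa\langle\bar\delta(x),\xi\rangle,\qquad x\in M\cap D(\bar\delta),\ \xi\in\cH_0.
\end{equation}
\end{theorem}

\begin{proof}
Let $F_0=\mathbb C\langle s_1,s_2,\dots\rangle$. The algebra $\tilde M_0$ generated by $M_0$ and $F_0$ is their algebraic free product. Define derivations $d,\partial$ from $\tilde M_0$ to $(L^2(\tilde M)\ovt L^2(\tilde M))^{\oplus\infty}\supset\cH$ by
$$d|_{M_0}=\delta,\quad d(s_j)=0,\qquad\partial|_{M_0}=0,\quad\partial(s_j)=e_j.$$
Both intertwine the adjoint operation with $J$.

\smallskip\noindent
{\bf Claim 1.} The derivations $d,\partial$ are closable. Let $V$ be the domain of the closure of $d\oplus\partial$. For $X\in V$ and $\xi\in\cH$ we have $E_M(X)\in D(\bar\delta)$ and
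\begin{equation}\label{adjoints}
\langle dX,\xi\rangle=\langle\bar\delta(E_M(X)),\xi\rangle,\qquad\langle\partial X,\xi\rangle=\langle X,\xi\#s\rangle.
\end{equation}

\noindent{\it Proof of Claim 1.}
The components of $\partial$ are free difference quotients with respect to free semicircular elements. So $\partial$ is closable and $\partial^*e_j=s_j$ \cite[Propositions 3.6, 3.8 and Corollary 4.2]{Vo98}. As $\partial$ is $M_0$-bimodular, the second formula follows.

Write $L^2(\tilde M)=\bigoplus_{k\geqslant0}H_k$, where $H_k$ is spanned by the words $x_0y_1x_1\cdots y_kx_k$ with $x_i\in M_0$, $y_i\in F_0$, and all letters other than $x_0,x_k$ of trace zero. Thus $H_0=L^2(M)$ and, by freeness,
$$H_k\cong L^2(M)\otimes L^2(F)^\circ\otimes L^2(M)^\circ\otimes\cdots\otimes L^2(F)^\circ\otimes L^2(M),$$
where $\circ$ denotes the orthogonal complement of $1$. The image of such a word under $d$ is $\sum_ix_0y_1\cdots y_i\delta(x_i)y_{i+1}\cdots x_k$. The $i$-th term lies in $(H_i\otimes H_{k-i})^{\oplus\infty}$, and these spaces are orthogonal for distinct pairs $(i,k)$. So the component of $dX$ in this space is obtained by projecting $X$ onto $H_k$ and applying $\delta$ in one tensor leg. Each component is therefore closable, and hence so is $d$. The component $i=k=0$ gives the first formula.\hfill$\square$

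\smallskip
Fix $t>0$ and consider on $V$ the non-symmetric form
$$q(X,Y)=t\langle dX,dY\rangle+\langle\partial X,\partial Y\rangle-\sqrt t\,\langle dX,\partial Y\rangle.$$
We have
\begin{equation}\label{coercive}
\re q(X,X)\geqslant\tfrac t2\|dX\|^2+\tfrac12\|\partial X\|^2\geqslant|\operatorname{Im}q(X,X)|.
\end{equation}
Thus $q$ is densely defined, closed and sectorial. The associated operator $L$, given by $\langle LX,Y\rangle=q(X,Y)$, yields a holomorphic contraction semigroup $e^{-rL}$ on $L^2(\tilde M)$, and $e^{-L}=\lim_k(1+L/k)^{-k}$ strongly \cite[Chapters VI and IX]{Ka66}.

\smallskip\noindent
{\bf Claim 2.} The operator $e^{-L}$ restricts to a unital trace preserving c.p.\ map on $\tilde M$.

\noindent{\it Proof of Claim 2.}
This is an argument of Beurling--Deny type; compare \cite{DL92,GIS96}. Since $q(1,\cdot)=q(\cdot,1)=0$, the semigroup fixes $1$ and preserves $\tau$. Let $\lambda>0$, $Z\in L^2(\tilde M)_+$ and $X=(1+\lambda L)^{-1}Z$. We show that $X\geqslant0$. The identity $q(X^*,Y^*)=\overline{q(X,Y)}$ implies $X=X^*$. Choose self-adjoint $X_n\in\tilde M_0$ converging to $X$ in the graph norm of $V$.

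Given $\eps>0$, take $g\in C^1(\mathbb R)$ vanishing on $[0,\infty)$, with $0\leqslant g'\leqslant1$ and $|g(r)-\min(r,0)|\leqslant\eps$. Put $Y_n=g(X_n)\leqslant0$. Let $W_n$ be the divided difference $(g(r)-g(r'))/(r-r')$ evaluated at the left and right actions of $X_n$, so that $0\leqslant W_n\leqslant1$. Approximating $g$ by polynomials in $C^1$ on compact intervals gives
$$Y_n\in V,\qquad dY_n=W_ndX_n,\qquad\partial Y_n=W_n\partial X_n.$$
Hence $(Y_n)$ is bounded in $V$. The Cauchy--Schwarz inequality for $W_n^{1/2}dX_n$ and $W_n^{1/2}\partial X_n$ gives $\re q(X_n,Y_n)\geqslant0$. Since $g(r)^2\leqslant rg(r)$, we get
$$\|Y_n\|_2^2\leqslant\langle X_n,Y_n\rangle+\lambda\re q(X_n,Y_n)=\langle Z,Y_n\rangle+o(1)\leqslant o(1).$$
Thus $\limsup_n\|(X_n)_-\|_2\leqslant\eps$ for every $\eps$, and $X\geqslant0$. The same argument applies to $\id\otimes d$ and $\id\otimes\partial$ on $\mathbb M_k(\mathbb C)\otimes\tilde M$. So the resolvents, and therefore $e^{-L}$, are completely positive.\hfill$\square$

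\smallskip
Let $\beta_t=e^{-L}|_M$. Fix $x\in M$ and put $X_r=e^{-rL}x$. For $r>0$ and $Y\in V$ we have $\frac d{dr}\langle X_r,Y\rangle=-q(X_r,Y)$. Taking $Y\in M_0$ and using \eqref{adjoints} gives $\frac d{dr}E_M(X_r)=-t\Delta E_M(X_r)$. Hence $E_M(X_r)=\phi_{tr}(x)$, and $E_M\circ\beta_t=\phi_t$.

Now suppose $x\in D(\bar\delta)$ and take $Y=\xi\#s$ with $\xi\in\cH_0$, so that $\partial Y=\xi$. By \eqref{adjoints}, the function $f(r)=\langle X_r,Y\rangle$ satisfies $f(0)=0$ and
$$f'(r)=-f(r)+\sqrt t\,\langle\bar\delta(\phi_{tr}(x)),\xi\rangle-t\langle dX_r,dY\rangle.$$
Therefore
$$\frac{f(1)}{\sqrt t}=\int_0^1e^{r-1}\langle\bar\delta(\phi_{tr}(x)),\xi\rangle\,dr-\sqrt t\int_0^1e^{r-1}\langle dX_r,dY\rangle\,dr.$$
As $t\to0$, the first term tends to $\kappa\langle\bar\delta(x),\xi\rangle$. The second tends to $0$, because \eqref{coercive} gives
$$t\int_0^1\|dX_r\|^2\,dr\leqslant\|x\|_2^2-\|X_1\|_2^2\leqslant\|x\|_2^2-\|\phi_t(x)\|_2^2\longrightarrow0.$$
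This proves \eqref{firstorder}.
\end{proof}

\begin{corollary}\label{inner}
If $(M)_1$ is rigid, then $\delta$ is approximately inner.
\end{corollary}

\begin{proof}
Let $\Omega_t$ be the cyclic vector in the $\tilde M$-$M$ bimodule of $\beta_t$. For $x\in M$ we have $\|[x,\Omega_t]\|^2=2\langle x-\phi_t(x),x\rangle$. Thus $\eps_t=\sup_{u\in\cU(M)}\|[u,\Omega_t]\|$ tends to $0$, and $\|[x,\Omega_t]\|\leqslant\sqrt{2t}\,\|\delta(x)\|$ for $x\in M_0$.

The vector $\Omega_t'$ of least norm in the closed convex hull of $\{u\Omega_tu^*\}_{u\in\cU(M)}$ is $M$-central. It satisfies $\|\Omega_t'-\Omega_t\|\leqslant\eps_t$ and $\|y\Omega_t'\|\leqslant\|y\|_2$ for $y\in\tilde M$. So $T_t\xi=(\xi\#s)\Omega_t'$ extends from $\cH_0$ to an $M$-bimodular contraction on $\cH$. Put $v_t=-(\kappa\sqrt t)^{-1}T_t^*\Omega_t$. For $x\in M_0$, the vectors $[x,v_t]$ are bounded in $t$. For $\xi\in\cH_0$,
$$\langle[x,v_t],\xi\rangle=-\frac{\langle[x,\Omega_t],(\xi\#s)\Omega_t\rangle}{\kappa\sqrt t}+O(\eps_t)=\frac{\langle\beta_t(x),\xi\#s\rangle}{\kappa\sqrt t}+O(\eps_t).$$
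By \eqref{firstorder}, $[x,v_t]\to\delta(x)$ weakly. Convex combinations of the $v_t$ give norm approximation on any finite subset of $M_0$.
\end{proof}

\section{Split bimodules and regularization}

Let $B$ be tracial, $\cM=B\ovt M$ and $\tilde\cM=B\ovt\tilde M$. Let $A$ be an amenable tracial von Neumann algebra.

\subsection{The split part of a completely positive map}\label{splitpart}
Let $D$ be the von Neumann algebra generated by $B$ and $A^{\op}$ on the direct sum of all cyclic $B$-$A$ bimodules, one from each isomorphism class. Every $B$-$A$ bimodule is then a normal representation of $D$. The algebra $\cD=D\ovt M$ is generated by commuting normal copies of $\cM$ and $A^{\op}$. This gives a $*$-homomorphism
$$\rho:\cE:=\cM\otimes_{\min}A^{\op}\longrightarrow\cD$$
with weakly dense range. Let $z\in\cE^{**}$ be its central cover. A positive functional $\omega$ on $\cE$ is \emph{split} if $\omega=z\omega$, that is, if $\omega=\varphi\circ\rho$ for some $\varphi\in\cD_*^+$.

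Call a c.p.\ map $\Psi:A\to\cM$ \emph{admissible} if $\Psi(1)\leqslant1$ and $\tau\circ\Psi\leqslant\tau$. It defines a positive functional $\omega_\Psi(x\otimes a^{\op})=\tau(x\Psi(a))$ on $\cE$, of norm $\tau(\Psi(1))$. In particular,
\begin{equation}\label{L1}
\|\Psi(a)\|_1\leqslant\tau(\Psi(1))\|a\|.
\end{equation}
By the Radon--Nikodym theorem, every positive functional below $\omega_\Psi$ comes from a unique admissible map.

\begin{definition}
Let $\Psi=\Psi^{\spl}+\Psi^{\sing}$ be the decomposition into admissible maps corresponding to $\omega_\Psi=z\omega_\Psi+(1-z)\omega_\Psi$. The \emph{split mass} of $\Psi$ is $\mass(\Psi)=\tau(\Psi^{\spl}(1))=\omega_\Psi(z)$.
\end{definition}

If $\omega_\Psi=\varphi\circ\rho$, then $\omega_{\phi_t\Psi}=\varphi\circ(\id_D\otimes\phi_t)\circ\rho$, since $\phi_t$ is symmetric. So composition with $\phi_t$ preserves split maps. For an admissible $\Psi$, put
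$$\Psi_r=(\phi_r\Psi)^{\sing},\qquad m(r)=\mass(\phi_r\Psi).$$
The map $\phi_{r+h}\Psi$ is the sum of $\phi_h\Psi_r$ and a split map of mass $m(r)$. Hence $m$ is non-decreasing and
\begin{equation}\label{flow}
\Psi_{r+h}=(\phi_h\Psi_r)^{\sing},\qquad\mass(\phi_h\Psi_r)=m(r+h)-m(r).
\end{equation}

\subsection{Singular vectors and free products}
We start with an elementary norm estimate, of the kind underlying the free Khintchine inequalities of \cite{RX06}.

\begin{lemma}\label{compress}
Let $w=x_0vx_k\in\tilde M$, where $x_0,x_k\in M$ and $v=y_1x_1\cdots x_{k-1}y_k$, $k\geqslant1$, is a product of trace zero elements $y_i\in F$, $x_i\in M$. Let $C$ be a unital C$^*$-algebra and $R=R^*\in C\otimes_{\min}M$. Then, in $C\otimes_{\min}\tilde M$,
$$\|R(1\otimes w)R\|\leqslant2\|x_0\|\|v\|\|x_k\|\,\|R\|\,\|(\id\otimes\tau)(R^2)\|^{1/2}.$$
\end{lemma}

\begin{proof}
Let $p$ be the projection of $L^2(\tilde M)$ onto the closed span of $1$ and the reduced words whose first letter is in $F$. Then $pxp=\tau(x)p$ for $x\in M$, and $(1-p)v(1-p)=0$. Thus $v=pv+(1-p)vp$. For $x\in M$ we have $\tau(x^*\cdot x)\leqslant\|x\|^2\tau$, so
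$$\|R(1\otimes xp)\|^2=\|(\id\otimes\tau(x^*\cdot x))(R^2)\|\leqslant\|x\|^2\|(\id\otimes\tau)(R^2)\|.$$
Apply this with $x=x_0$ and with $x=x_k^*$.
\end{proof}

\begin{proposition}\label{onestep}
Let $\Theta:A\to\tilde\cM$ be admissible and $\Psi=E_\cM\circ\Theta$. Then
$$\|\Theta(a)-\Psi(a)\|_2^2\leqslant8\,\mass(\Psi),\qquad a\in(A)_1.$$
\end{proposition}

\begin{proof}
Since $A$ is amenable, the bimodule of $\Theta$ carries a representation $\pi$ of $\tilde\cM\otimes_{\min}A^{\op}\supset\cE$. Let $\Omega$ be its cyclic vector, and let $f\in\pi(\cE)''$ be the image of $1-z$. Then $f$ commutes with $\pi(\cE)$, and $\|(1-f)\Omega\|^2=\mass(\Psi)$.

\smallskip\noindent
{\bf Claim.} If $y\in\tilde\cM$ and $E_\cM(y)=0$, then $f\pi(y)f=0$.

\noindent{\it Proof of the claim.}
Put $C=B\otimes_{\min}A^{\op}$, and view $C\otimes_{\min}\tilde M$ inside $\tilde\cM\otimes_{\min}A^{\op}$. The image of $1-z$ under $\pi|_\cE\oplus\rho$ is $f\oplus0$. This representation is normal on $\cM$, so $C\otimes_{\min}M$ and $\cE$ generate the same von Neumann algebra in it. Kaplansky's theorem gives a net of positive contractions $T_i\in C\otimes_{\min}M$ with $\pi(T_i)\to f$ and $\rho(T_i)\to0$ strongly.

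The positive contractions $c_i=(\id\otimes\tau)(T_i^2)\in C$ then tend to $0$ ultraweakly in $D$. Since $\pi|_C$ extends normally to $D$, we get $\pi(c_i)\to0$ strongly. Fix $\eps>0$, and put $k_i=(1+c_i/\eps)^{-1/2}\in C$ and $R_i=k_iT_ik_i$. Then $\pi(R_i)\to f$ strongly, $0\leqslant R_i\leqslant1$, and
$$(\id\otimes\tau)(R_i^2)\leqslant k_ic_ik_i\leqslant\eps.$$
For $w$ as in Lemma \ref{compress}, it follows that $\|f\pi(w)f\|\leqslant2\|x_0\|\|v\|\|x_k\|\sqrt\eps$. As $\eps$ is arbitrary and $f$ commutes with $B$, we obtain $f\pi(b\otimes w)f=0$ for all $b\in B$. So the normal map $y\mapsto f\pi(y-E_\cM(y))f$ vanishes on a weakly dense $*$-subalgebra of $\tilde\cM$, and hence everywhere.\hfill$\square$

\smallskip
Let $y=(\Theta(a)-\Psi(a))^*$, $Y=\pi(y\otimes a^{\op})$, $\Omega'=(1-f)\Omega$ and $m=\mass(\Psi)$. Then $\|Y\|\leqslant2$, both $\|Y\Omega\|$ and $\|Y^*\Omega\|$ are at most $\|y\|_2$, and $fYf=0$. Therefore
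$$\|y\|_2^2=\langle Y\Omega,\Omega\rangle=\langle Y\Omega,\Omega'\rangle+\langle\Omega',Y^*\Omega\rangle-\langle Y\Omega',\Omega'\rangle\leqslant2\sqrt m\,\|y\|_2+2m.$$
This gives $\|y\|_2\leqslant(1+\sqrt3)\sqrt m\leqslant\sqrt{8m}$.
\end{proof}

\subsection{A lower bound for the split mass}

\begin{theorem}\label{mass}
For every admissible $\Psi:A\to\cM$, every $a\in(A)_1$ and every $t>0$,
$$\|\Psi(a)\|_2^2-\|\phi_t(\Psi(a))\|_2^2\leqslant10\,\mass(\phi_t\Psi)^{1/2}.$$
\end{theorem}

\begin{proof}
Put $x_r=\Psi_r(a)$ and $y_r=\phi_r(\Psi(a))$. Both lie in $(\cM)_1$. By \eqref{L1} and \eqref{flow},
\begin{equation}\label{increments}
\|y_r-x_r\|_1\leqslant m(r),\qquad\|\phi_h(x_r)-x_{r+h}\|_1\leqslant m(r+h)-m(r).
\end{equation}

\noindent
{\bf Claim.} For almost every $r>0$ we have $x_r\in D(\bar\delta)$ and $\|\bar\delta(x_r)\|^2\leqslant32\,m'(r)$.

\noindent{\it Proof of the claim.}
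Let $k(r)=2m(r)-\|x_r\|_2^2$. By \eqref{increments},
$$0\leqslant\|x_r\|_2^2-\|\phi_h(x_r)\|_2^2\leqslant k(r+h)-k(r).$$
So $k$ is non-decreasing. Fix $r$ at which both $k$ and $m$ are differentiable. Dividing by $h$ and letting $h\to0$, we see from the spectral theorem that $x_r\in D(\Delta^{1/2})=D(\bar\delta)$.

Apply Proposition \ref{onestep} to $\Theta=(\id_B\otimes\beta_h)\circ\Psi_r$, for which $E_\cM\circ\Theta=\phi_h\Psi_r$. For $\xi\in B\odot\cH_0$, the element $\xi\#s\in\tilde\cM$ is orthogonal to $\cM$. So \eqref{flow} gives
$$|\langle(\id\otimes\beta_h)(x_r),\xi\#s\rangle|^2\leqslant8\,(m(r+h)-m(r))\,\|\xi\|^2.$$
Divide by $h$ and apply \eqref{firstorder} to the slices $(\tau(b^*\,\cdot)\otimes\id)(x_r)\in M\cap D(\bar\delta)$, $b\in B$. We obtain $\kappa^2|\langle\bar\delta(x_r),\xi\rangle|^2\leqslant8m'(r)\|\xi\|^2$. The claim follows, since $\kappa>1/2$ and $B\odot\cH_0$ is dense.\hfill$\square$

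\smallskip
Put $H(r)=\re\langle x_r,y_r\rangle+m(r)$. By \eqref{increments} and the symmetry of $\phi_h$,
\begin{gather}
\|y_r\|_2^2\leqslant H(r)\leqslant\|y_r\|_2^2+2m(r),\label{H1}\\
H(r+h)-H(r)\geqslant\re\langle x_r,y_{r+2h}-y_r\rangle.\label{H2}
\end{gather}
Let $0<\eps<t$. For $r\geqslant\eps$, the right side of \eqref{H2} is at least $-2h\|\Delta y_\eps\|_2$. So on $[\eps,t]$ the function $H$ is the sum of a non-decreasing and a linear function. It is therefore differentiable almost everywhere, and $H(t)-H(\eps)\geqslant\int_\eps^tH'$. By \eqref{H2} and the claim, almost everywhere
$$H'(r)\geqslant-2\re\langle x_r,\Delta y_r\rangle\geqslant-2\sqrt{32m'(r)}\,\|\bar\delta(y_r)\|.$$
Now $\int_0^tm'\leqslant m(t)$ and $\int_0^t\|\bar\delta(y_r)\|^2dr\leqslant1/2$. The Cauchy--Schwarz inequality gives $H(\eps)-H(t)\leqslant8\sqrt{m(t)}$. By \eqref{H1} and $m(t)\leqslant1$, we get $\|y_\eps\|_2^2-\|y_t\|_2^2\leqslant10\sqrt{m(t)}$. Let $\eps\to0$.
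\end{proof}

\section{Normalizers of amenable subalgebras}

\begin{theorem}\label{normalizer}
Let $B$ be tracial and $A\subset\cM=B\ovt M$ an amenable von Neumann subalgebra. Let $G$ be a group with $\cU(A)\subset G\subset\mathcal N_\cM(A)$, and put $P=G''$. Assume that $Pp$ is not amenable relative to $B$, for any non-zero projection $p\in P'\cap\cM$.

Then $(A)_1$ is rigid. If moreover $A\nprec_\cM B$, then $(P)_1$ is rigid.
\end{theorem}

\begin{proof}
For the first assertion it suffices to prove the following statement.
\begin{itemize}
\item[$(*)$] Every non-zero projection $p\in P'\cap\cM$ dominates a non-zero projection $p'\in P'\cap\cM$ such that $(A)_1p'$ is rigid.
\end{itemize}
Indeed, a maximal orthogonal family of such projections $p'$ then has sum $1$. Its finite partial sums approximate $1$ in $\|\cdot\|_2$, so $(A)_1$ is rigid.

Fix $p$. Let $\Psi(a)=ap$, $\omega_t=\omega_{\phi_t\Psi}$ and $m_0=\lim_{t\to0}\mass(\phi_t\Psi)$. Note that $\|x-\phi_t(x)\|_2^2\leqslant\|x\|_2^2-\|\phi_t(x)\|_2^2$. So if $m_0=0$, then $(A)_1p$ is rigid by Theorem \ref{mass}. Assume from now on that $m_0>0$.

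We use the notation of Section \ref{splitpart}. Write $z\omega_t=\varphi_t\circ\rho$ with $\varphi_t\in\cD_*^+$. Let $\cK=L^2(D)$ be the standard form of $D$ \cite{Ha75}, viewed as a $B$-$B$ bimodule with its involution. Let
$$\xi_t\in L^2(\cD)=\cK\otimes L^2(M)$$
be the vector of the positive cone which implements $\varphi_t$. With $b_t=(\phi_t\Psi)^{\spl}(1)$ we have
\begin{equation}\label{marginal}
\langle x\xi_t,\xi_t\rangle=\tau(xb_t)\quad(x\in\cM),\qquad0\leqslant b_t\leqslant\phi_t(p),\qquad\tau(b_t)\geqslant m_0.
\end{equation}

Let $u\in G$. By the definition of $D$, there is an automorphism $\gamma_u$ of $D$ which fixes $B$ pointwise and sends $a^{\op}$ to $(uau^*)^{\op}$. Its canonical implementation $V_u\in\cU(\cK)$ commutes with the involution and with both actions of $B$. We also write $V_u$ for its amplifications. By Lemma \ref{bounded}, $\xi_t$ and $V_u\xi_t$ are self-adjoint elements of $\hat B\ovt M$ of operator norm at most $2$. We may therefore apply Lemmas \ref{peterson} and \ref{leibniz} to them, with $\hat B$ in place of $B$.

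\smallskip\noindent
{\bf Claim 1.} For $u\in G$ and $a\in\cU(A)$ we have, as $t\to0$,
$$\|u(V_u\xi_t)u^*-\xi_t\|_2\to0,\qquad\|a\xi_t-a^{\op}\xi_t\|_2\to0,\qquad\|ub_tu^*-b_t\|_1\to0.$$

\noindent{\it Proof of Claim 1.}
Let $\Omega_t$ be the cyclic vector in the $\cM$-$P$ bimodule of the map $y\mapsto\phi_t(yp)$. It implements $\omega_t$, and for $u\in G$,
$$\|u\Omega_t-\Omega_tu\|^2=2\tau(p)-2\re\tau(u\phi_t(u^*p))\to0.$$
Since $z\omega_t\leqslant\omega_t$, we get $\|a\xi_t-a^{\op}\xi_t\|_2\leqslant\|a\Omega_t-\Omega_ta\|\to0$.

Define automorphisms $\sigma_u(x\otimes a^{\op})=uxu^*\otimes(uau^*)^{\op}$ of $\cE$ and $\hat\sigma_u=\operatorname{Ad}(u)\circ(\gamma_u\otimes\id)$ of $\cD$. The vector $u^*\Omega_tu$ implements $\omega_t\circ\sigma_u$, so $\|\omega_t\circ\sigma_u-\omega_t\|\to0$. Since $\rho\circ\sigma_u=\hat\sigma_u\circ\rho$, the projection $z$ is $\sigma_u$-invariant. Thus
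$$\|\varphi_t\circ\hat\sigma_u-\varphi_t\|=\|z(\omega_t\circ\sigma_u-\omega_t)\|\to0.$$
Restriction to $\cM$ gives the last assertion. The canonical implementation of $\hat\sigma_u$ is $\xi\mapsto u(V_u\xi)u^*$. So the first assertion follows from the Powers--St{\o}rmer inequality for standard forms \cite{Ha75}.\hfill$\square$

\smallskip\noindent
{\bf Claim 2.} $\lim_{h\to0}\limsup_{t\to0}\|\td_h(\xi_t)\|=0$.

\noindent{\it Proof of Claim 2.}
We adapt the spectral gap argument of \cite[Section 5]{OP08}. If the claim fails, there are $c>0$ and $h_n,t_n\to0$ such that the vectors $\eta_n=\td_{h_n}(\xi_{t_n})\in\cK\otimes\cH$ satisfy $c\leqslant\|\eta_n\|\leqslant1$. Write $\zeta_n=\zeta_{h_n}$. Recall that $\|\td_{h_n}(x)\|\to0$ for each $x\in\cM$, and that $V_u$ commutes with $\td_h$. Lemma \ref{peterson}, \eqref{marginal} and Claim 1 give
\begin{gather}
\limsup_n\|\zeta_n(x)\eta_n\|\leqslant\limsup_n\|x\xi_{t_n}\|_2\leqslant\|xp\|_2,\qquad x\in\cM,\label{gap1}\\
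\|\zeta_n(u)(V_u\eta_n)\zeta_n(u^*)-\eta_n\|\to0,\qquad u\in G.\label{gap2}
\end{gather}

By Stinespring's theorem, there is an isometry $W_n:L^2(M)\to L^2(M)\otimes\ell^2$ with $W_n^*(x\otimes1)W_n=\zeta_n(x)$ for $x\in M$. Let it act on the left leg of $\cH$. We get an isometry $W_n:\cK\otimes\cH\to\cK\otimes\cH\otimes\ell^2$ which commutes with $V_u$ and with the right action of $\cM$, and satisfies $W_n^*xW_n=\zeta_n(x)$ for $x\in\cM$. On the target space, the left action of $\cM$ extends to $\langle\cM,e_B\rangle=B\ovt\mathbb B(L^2(M))$. Put $\eta_n'=W_n\eta_n$ and, taking the limit along a free ultrafilter, define
$$\psi(T)=\lim_n\langle T\eta_n',\eta_n'\rangle,\qquad T\in\langle\cM,e_B\rangle.$$
Then $\psi(1)\geqslant c^2$. By \eqref{gap1}, $|\psi(x)|\leqslant\|x\|_2$ for $x\in\cM$, so $\psi|_\cM$ is normal.

Fix $u\in G$. The contraction $S_n\eta=(V_u\eta)\zeta_n(u^*)$ commutes with $\langle\cM,e_B\rangle$. By \eqref{gap2}, $\langle uS_n\eta_n',\eta_n'\rangle-\|\eta_n'\|^2\to0$, and hence $\|uS_n\eta_n'-\eta_n'\|\to0$. For $T\geqslant0$ it follows that
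$$\psi(T)=\lim_n\langle u^*TuS_n\eta_n',S_n\eta_n'\rangle\leqslant\psi(u^*Tu).$$
The same holds for $u^*$, so $\psi$ is $G$-central. Being normal on $\cM$, it is $P$-central, by the Cauchy--Schwarz inequality and Kaplansky's theorem.

The density $k\in L^1(\cM)_+$ of $\psi|_\cM$ is thus non-zero and commutes with $P$. Choose a non-zero spectral projection $q=1_{[\eps,\infty)}(k)$ with $\eps>0$, and let $y=k^{-1/2}q\in P'\cap\cM$. The functional $\psi(y\cdot y)$ shows that $Pq$ is amenable relative to $B$, a contradiction.\hfill$\square$

\smallskip
We can now prove $(*)$. Let $b$ be a weak cluster point of $b_t$ as $t\to0$. By \eqref{marginal} and Claim 1, we have $b\in P'\cap\cM$, $0\leqslant b\leqslant p$ and $b\neq0$. In $\hat B\ovt M$, \eqref{marginal} says that $E_\cM(\xi_t^2)=b_t$. The operators $E_\cM$ and $a^{\op}$ act on the first tensor leg, so they commute with $\td_h$. For $a\in\cU(A)$, Lemma \ref{leibniz}(1) gives
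\begin{align*}
\|\td_h(ab_t)\|\leqslant\|\td_h(a\xi_t^2)\|&\leqslant2\|\td_h(a\xi_t)\|+2\|\td_h(\xi_t)\|\\
&\leqslant4\|\td_h(\xi_t)\|+2\|a\xi_t-a^{\op}\xi_t\|_2.
\end{align*}
Letting $t\to0$, we get $\|\td_h(ab)\|\leqslant4\limsup_{t\to0}\|\td_h(\xi_t)\|$. The right side does not depend on $a$, so $\cU(A)b$ is rigid by Claim 2. Take a non-zero projection $p'=1_{[\eps,1]}(b)$ with $\eps>0$. As $p'\in b\cM$, Lemma \ref{leibniz} shows that $(A)_1p'$ is rigid. This proves $(*)$ and the first assertion.

For the second assertion we use Peterson's mixing argument \cite[Section 4]{Pe06}. Let $a_i\in\cU(A)$ satisfy $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in\cM$. Fix $h>0$ and $u\in G$, and put $a_i'=u^*a_i^*u\in\cU(A)$. Since $u=a_iua_i'$, Lemma \ref{peterson} gives
\begin{equation}\label{mix}
\|\td_h(u)-\zeta_h(a_i)\td_h(u)\zeta_h(a_i')\|\leqslant20\sup_{a\in(A)_1}\|\td_h(a)\|^{1/2}.
\end{equation}
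Consider vectors $\eta=c\otimes xe_jy$ and $\eta'=c'\otimes x'e_{j'}y'$ of $L^2(B)\otimes\cH$, with $c,c'\in(B)_1$ and $x,y,x',y'\in(M)_1$. Then
\begin{align*}
|\langle\zeta_h(a_i)\eta\,\zeta_h(a_i'),\eta'\rangle|&\leqslant\|E_B(\zeta_h(a_i)(1\otimes xx'^*))\|_2\\
&=\|E_B(a_i(1\otimes\zeta_h(xx'^*)))\|_2\to0.
\end{align*}
Such vectors span a dense subspace, so $\zeta_h(a_i)\td_h(u)\zeta_h(a_i')\to0$ weakly. Thus $\|\td_h(u)\|$ is bounded by the right side of \eqref{mix}. Hence $G$ is rigid, and so is $(P)_1$ by Lemma \ref{leibniz}(2).
\end{proof}

\section{Absence and uniqueness of Cartan subalgebras}

\subsection{Proof of Theorem \ref{rigid}}
Let $A\subset M$ be diffuse, amenable and regular. Apply Theorem \ref{normalizer} with $B=\mathbb C$ and $G=\mathcal N_M(A)$. Here $P=M$ is a non-amenable factor, and $A\nprec_M\mathbb C$ because $A$ is diffuse. So $(M)_1$ is rigid for every real closable derivation into $\cH$.\hfill$\square$

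\subsection{Proof of Theorem \ref{main}}
First suppose that $M_0$ contains a non-amenability set $S$. The inequality $\|\xi\|^2\leqslant K^2|S|\sum_{x\in S}\|[x,\xi]\|^2$ passes to direct sums, so it holds on $\cH$. If $[x,v_i]\to\delta(x)$ for all $x\in M_0$, then $(v_i)$ is Cauchy, so $\delta$ is inner and hence bounded. Thus an unbounded $\delta$ is not approximately inner.

Now let $\delta$ be any derivation as in the statement. By Corollary \ref{inner}, $(M)_1$ is not rigid. Together with \cite[Corollary 4.6]{Pe06} this proves (1). Part (2) then follows from Theorem \ref{rigid}.

For (3), suppose that $A\subset\cM=B\ovt M$ is a Cartan subalgebra. The center of $\cM$ is that of $B$. If $\cM p$ were amenable relative to $B$ for a non-zero central projection $p$, then restricting the corresponding functional to $p\otimes\mathbb B(L^2(M))$ would show that $M$ is amenable. So Theorem \ref{normalizer} applies with $P=\cM$. Since $(M)_1$ is not rigid, we conclude that $A\prec_\cM B$. By \cite[Lemma 3.5]{Va08}, this implies $B'\cap\cM\prec_\cM A'\cap\cM=A$. That is impossible, because $B'\cap\cM$ is of type II$_1$ and $A$ is abelian.\hfill$\square$

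\subsection{Proof of Corollary \ref{fisher}}
By \cite[Theorem 13]{Da08}, $M$ is a II$_1$ factor without property Gamma, so it is non-amenable \cite{Co76}. Let $\partial_j$ be the free difference quotients on $\mathbb C\langle X_1,\dots,X_n\rangle$. The derivation $\delta=(\partial_1,\dots,\partial_n)$ is real, and it is closable by \cite[Corollary 4.2]{Vo98}.

Put $R=M\ovt M^{\op}$. Identify the coarse bimodule with $L^2(R)$, so that the bimodule structure is left multiplication. The map $v\mapsto([X_i,v])_{i=1}^n$ from $L^2(R)$ to $L^2(R)^{\oplus n}$ is right $R$-modular. The closure of its range therefore has $R$-dimension at most $1$. If $\delta$ were approximately inner, this closure would contain the vectors $(\partial_jX_i)_{i=1}^n$ for $1\leqslant j\leqslant n$. These generate $L^2(R)^{\oplus n}$, which has dimension $n\geqslant2$. So $\delta$ is not approximately inner, and Theorem \ref{main} applies.\hfill$\square$

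\subsection{Proof of Theorem \ref{groups}}
Since $\beta_1^{(2)}(\Gamma)>0$, the group $\Gamma$ is non-amenable and has an unbounded cocycle $c:\Gamma\to\ell^2(\Gamma)$ for the left regular representation \cite{BV97,PT11}. Passing to the real or imaginary part, we may take $c$ real valued. Let $M=L(\Gamma)$ and, as in \cite{Pe06}, define a real derivation on $\mathbb C\Gamma$ by
$$\delta(u_g)=i\sum_{k\in\Gamma}c(g)(k)\,u_k\otimes u_k^*u_g.$$
The vectors $\delta(u_g)$ are mutually orthogonal. So $\delta$ is closable and $\phi_t(u_g)=\exp(-t\|c(g)\|^2)u_g$.

Put $B=N$ and $\cM=N\ovt L(\Gamma)$. Let $\theta:N\to\cM$ be the trace preserving embedding given by $\theta(xu_g)=xu_g\otimes u_g$ for $x\in Q$, $g\in\Gamma$. We apply Theorem \ref{normalizer} to $\theta(A)$ and $G=\theta(\mathcal N_N(A))$, so that $P=\theta(N)$. If a functional $\psi$ witnessed the amenability of some $Pp$ relative to $B$, then $f\mapsto\tau(p)^{-1}\psi(p(1\otimes f)p)$ would be an invariant mean on $\ell^\infty(\Gamma)$. So the hypothesis of that theorem holds. Since $c$ is unbounded, the set $\{u_g\otimes u_g\}_{g\in\Gamma}\subset(P)_1$ is not rigid. Therefore $\theta(A)\prec_\cM B$.

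For $a\in A$, $x,y\in(N)_1$ and $g,k\in\Gamma$ we have
$$\|E_B((x\otimes u_g)\theta(a)(y\otimes u_k))\|_2\leqslant\|E_Q(au_{kg})\|_2.$$
So by Popa's criterion, $A\nprec_NQ$ would imply $\theta(A)\nprec_\cM B$. Hence $A\prec_NQ$.

As $\Gamma$ is infinite, $L(\Gamma)$ is diffuse, and so are its maximal abelian subalgebras. The case $Q=\mathbb C$ therefore shows that $L(\Gamma)$ has no Cartan subalgebra. The case $Q=L^\infty(X)$, together with \cite[Theorem A.1]{Po01}, gives the uniqueness statement.\hfill$\square$

\subsection{Proof of Corollary \ref{betti}}
We may assume that one of the two numbers, say $\beta_1^{(2)}(\Gamma)$, is positive. By Theorem \ref{groups}, the isomorphism can be composed with an inner automorphism so that it carries $L^\infty(X)$ onto $L^\infty(Y)$. The actions are then orbit equivalent \cite{Si55}, and $\ell^2$-Betti numbers are invariant under orbit equivalence \cite{Ga02}.\hfill$\square$

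\begin{thebibliography}{Da10b}

\bibitem[BV97]{BV97} M. Bekka and A. Valette, Group cohomology, harmonic functions and the first $L^2$-Betti number, Potential Anal. 6 (1997).
\bibitem[CP10]{CP10} I. Chifan and J. Peterson, Some unique group-measure space decomposition results, Duke Math. J. 162 (2013).
\bibitem[Co76]{Co76} A. Connes, Classification of injective factors, Ann. of Math. 104 (1976).
\bibitem[Da08]{Da08} Y. Dabrowski, A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption, J. Funct. Anal. 258 (2010).
\bibitem[Da10a]{Da10a} Y. Dabrowski, A non-commutative path space approach to stationary free stochastic differential equations, preprint (2010).
\bibitem[Da10b]{Da10b} Y. Dabrowski, A free stochastic partial differential equation, Ann. Inst. Henri Poincar\'e Probab. Stat. 50 (2014).
\bibitem[DI12]{DI12} Y. Dabrowski and A. Ioana, Unbounded derivations, free dilations and indecomposability results for II$_1$ factors, Trans. Amer. Math. Soc. 368 (2016); arXiv:1212.6425.
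\bibitem[DL92]{DL92} E. B. Davies and J. M. Lindsay, Non-commutative symmetric Markov semigroups, Math. Z. 210 (1992).
\bibitem[Di26a]{Di26a} C.-P. Diez, Obata's rigidity theorem in free probability, arXiv:2603.05466.
\bibitem[Di26b]{Di26b} C.-P. Diez, Convexity, the spectrum of free Laplacians and geometric consequences: a free KLS bound, arXiv:2610.22109.
\bibitem[EL77]{EL77} E. Effros and E. C. Lance, Tensor products of operator algebras, Adv. Math. 25 (1977).
\bibitem[Ga02]{Ga02} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, Publ. Math. IH\'ES 95 (2002).
\bibitem[GIS96]{GIS96} D. Guido, T. Isola and S. Scarlatti, Non-symmetric Dirichlet forms on semifinite von Neumann algebras, J. Funct. Anal. 135 (1996).
\bibitem[Ha75]{Ha75} U. Haagerup, The standard form of von Neumann algebras, Math. Scand. 37 (1975).
\bibitem[Io12]{Io12} A. Ioana, Cartan subalgebras of amalgamated free product II$_1$ factors, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
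\bibitem[Io18]{Io18} A. Ioana, Rigidity for von Neumann algebras, Proceedings of the ICM (2018).
\bibitem[Ka66]{Ka66} T. Kato, Perturbation theory for linear operators, Springer, 1966.
\bibitem[KV16]{KV16} A. S. Krogager and S. Vaes, Thin II$_1$ factors with no Cartan subalgebras, Kyoto J. Math. 59 (2019).
\bibitem[KW26]{KW26} M. Kumar and M. Wirth, Coarse rigidity in von Neumann algebras via derivations, arXiv:2609.26496.
\bibitem[OP07]{OP07} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra, Ann. of Math. 172 (2010).
\bibitem[OP08]{OP08} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra II, Amer. J. Math. 132 (2010); arXiv:0807.4270.
\bibitem[Pe06]{Pe06} J. Peterson, $L^2$-rigidity in von Neumann algebras, Invent. Math. 175 (2009).
\bibitem[PT11]{PT11} J. Peterson and A. Thom, Group cocycles and the ring of affiliated operators, Invent. Math. 185 (2011).
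\bibitem[Po01]{Po01} S. Popa, On a class of type II$_1$ factors with Betti numbers invariants, Ann. of Math. 163 (2006).
\bibitem[Po03]{Po03} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I, Invent. Math. 165 (2006).
\bibitem[Po06]{Po06} S. Popa, On the superrigidity of malleable actions with spectral gap, J. Amer. Math. Soc. 21 (2008).
\bibitem[PV09]{PV09} S. Popa and S. Vaes, Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity, Invent. Math. 182 (2010).
\bibitem[PV11]{PV11} S. Popa and S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups, Acta Math. 212 (2014).
\bibitem[RX06]{RX06} \'E. Ricard and Q. Xu, Khintchine type inequalities for reduced free products and applications, J. Reine Angew. Math. 599 (2006).
\bibitem[Sa90]{Sa90} J.-L. Sauvageot, Quantum Dirichlet forms, differential calculus and semigroups, Lecture Notes in Math. 1442, Springer, 1990.
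\bibitem[Sh99]{Sh99} D. Shlyakhtenko, $A$-valued semicircular systems, J. Funct. Anal. 166 (1999).
\bibitem[Sh07]{Sh07} D. Shlyakhtenko, Lower estimates on microstates free entropy dimension, Anal. PDE 2 (2009).
\bibitem[Si55]{Si55} I. M. Singer, Automorphisms of finite factors, Amer. J. Math. 77 (1955).
\bibitem[Va08]{Va08} S. Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Va10]{Va10} S. Vaes, One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor, Math. Ann. 355 (2013).
\bibitem[Vo95]{Vo95} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory III, Geom. Funct. Anal. 6 (1996).
\bibitem[Vo98]{Vo98} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V, Invent. Math. 132 (1998).

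\end{thebibliography}

\end{document}
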